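\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Sp}{\mathbb S}
\newcommand{\ii}{{\rm i}}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\om}{\omega}
\newcommand{\pa}{\partial}
\newcommand{\od}{\omega\cdot\partial_\varphi}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cB}{\mathcal B}
\newcommand{\cR}{\mathcal R}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

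\begin{document}

\title[KAM for NLS on spheres and Zoll manifolds]{KAM for the nonlinear Schr\"odinger equation on spheres and Zoll manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct linearly stable invariant tori of arbitrarily large dimension for the cubic Schr\"odinger equation on the round sphere $\Sp^n$, $n\ge2$. The equation contains no external parameter, and stability holds in every Sobolev space, with no symmetry imposed on the perturbation. We also obtain linearly stable quasi-periodic solutions of the forced nonlinear Schr\"odinger equation on every Zoll manifold.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article is concerned with invariant tori of the cubic Schr\"odinger equation on the round sphere,
\begin{equation}\label{nls}\tag{NLS}
\ii\pa_tu=\Delta u\pm|u|^2u,\qquad x\in\Sp^n,\quad n\ge2 .
\end{equation}
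Here $\Delta$ is the nonnegative Laplace--Beltrami operator, and the volume is normalized to $1$. The eigenvalues of $\Delta$ are $\lambda_k=k(k+n-1)$, with multiplicities of order $k^{n-1}$. We denote by $Y_k=c_k(x_1+\ii x_2)^k$, $c_k>0$, the $L^2$-normalized highest weight harmonic of degree $k$.

For every mass $\mathfrak m>0$ the equation has the plane wave solution $\sqrt{\mathfrak m}\,e^{-\ii\rho t}$, where $\rho=\pm\mathfrak m$. If $\rho>-n/2$, the small oscillations around it have frequencies
\[
\mu_k=\sqrt{\lambda_k(\lambda_k+2\rho)} .
\]
On functions of mean zero they are diagonalized by the map
\begin{equation}\label{bogo}
\mathfrak Bz=D\re z+\ii D^{-1}\im z,\qquad D=\Delta^{1/4}(\Delta+2\rho)^{-1/4}.
\end{equation}
We shall excite $d$ of these oscillations, with degrees $1\le k_1<\dots<k_d$. We call the degrees \emph{lacunary} if each $k_j$ exceeds a threshold depending only on $n,k_1,\dots,k_{j-1}$. The thresholds are fixed in Lemma \ref{lem:twist}. We put $\bar\om=(\mu_{k_1},\dots,\mu_{k_d})$.

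\begin{theorem}\label{thm:main}
Let $n\ge2$, $d\ge1$, and let $k_1<\dots<k_d$ be lacunary. For almost every $\mathfrak m>0$ with $\rho>-n/2$ there are $\e_0,C>0$ and, for $0<\e<\e_0$, a compact set $\cG_\e\subset[1,2]^d$ with
\[
{\rm meas}([1,2]^d\setminus\cG_\e)\le C\e
\]
and with the following property. For each $\xi\in\cG_\e$ there are a number $\om_0=\rho+O(\e^2)$, a Diophantine vector $\om=\bar\om+O(\e^2)$ and a function
\begin{equation}\label{profile}
Q(\vp,x)=\sqrt{\mathfrak m}\Big(1+\e\,\mathfrak B\sum_{j=1}^d\sqrt{\xi_j}\,e^{-\ii\vp_j}Y_{k_j}+O(\e^2)\Big)\quad\text{in }C^\infty(\T^d\times\Sp^n)
\end{equation}
such that:

$\bullet$ the set $\mathcal T=\{e^{-\ii\theta}Q(\vp,\cdot)\}$ is an embedded torus of dimension $d+1$, and every function $u(t)=e^{-\ii(\theta+\om_0t)}Q(\vp+\om t,\cdot)$ solves \eqref{nls};

$\bullet$ the torus is linearly stable: for every $s\ge0$, the solutions $h$ of the equation linearized at $u$ satisfy
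\begin{equation}\label{stab}
\sup_{t\in\R}\,{\rm dist}_{H^s}\big(h(t),T_{u(t)}\mathcal T\big)\le C_s\|h(0)\|_{H^s},
\end{equation}
where $C_s$ depends only on $s$ and $\mathcal T$.
\end{theorem}

The tangent space appears in \eqref{stab} because neighbouring tori have different frequencies. The mass $\mathfrak m$ is a conserved quantity of the solution, and the equation does not depend on it. It can be arbitrarily large in the defocusing case. Letting $\mathfrak m$ and $\e$ tend to zero, we obtain:

\begin{corollary}
For either sign, every $n\ge2$ and every $d\ge1$, the zero solution of \eqref{nls} is a limit in $C^\infty(\Sp^n)$ of linearly stable invariant tori of dimension $d+1$.
\end{corollary}

The linear part of the proof uses only the periodicity of the geodesic flow. Let $M$ be a Zoll manifold, that is, a compact connected Riemannian manifold of dimension $n\ge2$ whose geodesics are all closed with minimal period $2\pi$. Consider
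\begin{equation}\label{forced}
\ii\pa_tu=(\Delta+V(x))u+\e\nabla_uf(\om t,x,u),\qquad x\in M .
\end{equation}
Here $V\in C^\infty(M;\R)$ satisfies $\Delta+V>0$, the function $f$ belongs to $C^\infty(\T^d\times M\times\C;\R)$, and $\nabla_u$ is the gradient in $\C=\R^2$.

\begin{theorem}\label{thm:zoll}
There are compact sets $\cG_\e\subset[1,2]^d$, whose measure tends to $1$ as $\e\to0$, such that for $\om\in\cG_\e$ equation \eqref{forced} has a solution $u=Q(\om t,x)$ with $Q\in C^\infty(\T^d\times M)$. For every $s\ge0$, the solutions of the equation linearized at $u$ satisfy $\sup_t\|h(t)\|_{H^s}\le C_s\|h(0)\|_{H^s}$.
\end{theorem}

KAM tori for the Schr\"odinger equation without external parameters were first obtained on an interval, by Kuksin and P\"oschel \cite{KP}. On flat tori of higher dimension we refer to \cite{Bou,EK,BB13} for equations with parameters, and to \cite{GXY,PP,Wa} for equations without them. These works rely on the fact that a product of exponentials is an exponential.

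Much less is known on curved manifolds. Periodic solutions were constructed in \cite{BBP} for wave equations on Zoll manifolds, and in \cite{BP} on homogeneous spaces. Berti, Corsi and Procesi \cite{BCP} obtained quasi-periodic solutions of forced equations on homogeneous spaces, without information on their stability. Reducibility is proved in \cite{CHP} for central functions on $SU(2)$ and $SO(3)$, where the eigenvalues are simple. Gr\'ebert and Paturel \cite{GP} proved a KAM theorem for the Klein--Gordon equation on spheres. It uses external parameters, and it needs the smoothing effect of the Klein--Gordon nonlinearity. To our knowledge, Theorem \ref{thm:main} is the first KAM theorem with full linear stability for \eqref{nls}, and Theorem \ref{thm:zoll} is the first construction of quasi-periodic solutions on a general Zoll manifold.

The obstacle is that the linearized nonlinearity is a multiplication operator. Such an operator splits $\lambda_k$ into a cluster whose cardinality grows and whose width in general does not shrink as $k\to\infty$ \cite{We}. Hence one cannot impose second Melnikov conditions uniformly in $k$.

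For linear equations this obstacle was overcome by Feola, Gr\'ebert and Nguyen \cite{FGN}, and their idea is the basis of this paper. They alternate averaging along the geodesic flow, which goes back to \cite{We,CdV,BGMR}, with elimination of time, until the remainder is strongly smoothing. The smoothing then pays for Melnikov conditions that lose space derivatives, as in \cite{BBHM,Mon}. The scheme of regularization followed by reducibility originates in \cite{BBM}. See \cite{BM,FMT} for its use in higher dimensional fluid equations.

\medskip\noindent{\bf Scheme of the proof.}
Sections \ref{sec:reg} and \ref{sec:kam} carry out the procedure of \cite{FGN} in the form that a nonlinear problem requires. The perturbation couples $h$ with $\bar h$ and depends on parameters, and the estimates must be tame. We prove tame estimates only in $\vp$ and recover regularity in $x$ from the equation. A single pseudo-differential seminorm is then enough.

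In Section \ref{sec:plane} we construct approximate tori. As in Faou, Gauckler and Lubich \cite{FGL}, we work near a plane wave and use its mass to remove the integer resonances between the $\lambda_k$. This does not remove the multiplicities: each $\mu_{k_j}$ is both a tangential and a normal frequency. We therefore look for tori that are equivariant under rotations of the $(x_1,x_2)$ plane, in analogy with the travelling waves of \cite{BFM}. All harmonics of degree $k_j$ orthogonal to $Y_{k_j}$ have smaller angular momentum than $Y_{k_j}$. Because of this sign, the resonant modes are not forced, and their resonant interaction is Hermitian. No non-degeneracy of that interaction has to be checked.

In Section \ref{sec:newton} we split off the tangential directions, following the idea of \cite{LGJV,BB15}. Section \ref{sec:proof} contains the Nash--Moser iteration, the measure estimates and the proof of stability.

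\medskip\noindent{\bf Notation.}
We write $a\lesssim b$ for $a\le Cb$, where $C$ is independent of $\e$, of the parameter set and of the iteration indices. With $\lesssim_s$ the constant may also depend on $s$. We put $\jb l=1+|l|$.

\section{Functional setting}

\subsection{Spectral decomposition and pseudo-differential operators}
Let $\Psi^m$ be the Fr\'echet space of classical pseudo-differential operators of order $m$ on $M$. We use the following standard facts \cite{Ho}. The embeddings $\Psi^m\subset\mathcal L(H^s,H^{s-m})$ are continuous. Products and commutators are continuous from $\Psi^m\times\Psi^{m'}$ to $\Psi^{m+m'}$ and $\Psi^{m+m'-1}$ respectively. The space $\Psi^{-n}$ embeds in the Hilbert--Schmidt class.

By Colin de Verdi\`ere \cite{CdV} there is a positive operator $K\in\sqrt{\Delta+V}+\Psi^{-1}$ that commutes with $\Delta+V$ and has spectrum in $\mathbb N+\alpha_0$, for some $\alpha_0>0$. In the setting of Theorem \ref{thm:main} we take $K=(\Delta+(n-1)^2/4)^{1/2}$ and $\alpha_0=(n-1)/2$. We put $E_k=\ker(K-k-\alpha_0)$. Weyl's law gives $\dim E_k\lesssim\jb k^n$. By Egorov's theorem, $(t,A)\mapsto e^{\ii tK}Ae^{-\ii tK}$ is continuous from $\R\times\Psi^m$ to $\Psi^m$. It is $2\pi$-periodic in $t$.

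We equip $L^2(M;\C)$ with the real scalar product $(u,v)=\re\int u\bar v$. Let $\Psi^m_\R$ be the space of operators $h\mapsto A_1h+A_2\bar h$ with $A_1,A_2\in\Psi^m$. The two terms are called the complex linear and the antilinear part. An operator is \emph{Hamiltonian} if it has the form $\ii A$, with $A$ symmetric for $(\cdot,\cdot)$. Hamiltonian operators form a Lie algebra.

\subsection{Norms}
All objects depend on a parameter in a metric space $\cP$. \emph{Every norm or seminorm is understood as the supremum over $\cP$ plus the corresponding Lipschitz seminorm.} The frequency $\om:\cP\to\R^d$ has norm $\lesssim1$.

Let $A$ be a function on $\T^d$ with values in a space with seminorm $\cN$. We put
\[
|A|_{s,\cN}=\sum_{l\in\Z^d}\jb l^s\cN(\widehat A(l)),\qquad s\ge0,
\]
where real spaces are complexified to define the Fourier coefficients. A bounded bilinear map satisfies
\begin{equation}\label{tame}
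|AB|_s\lesssim_s|A|_s|B|_0+|A|_0|B|_s .
\end{equation}
We denote by $\|\cdot\|_s$ the norm of $H^s(\T^d\times M)$, and fix an integer $s_0>(n+d)/2$. Then $|h|_{s,H^m}\lesssim\|h\|_{s+m+s_0}$. The interpolation inequalities and Moser's estimates for products and compositions hold for these parameter dependent norms.

\subsection{A class of linear equations}\label{sec:class}
Sections \ref{sec:reg} and \ref{sec:kam} use the following hypotheses.

\smallskip
{\bf(H1)} $\cH=\bigoplus_{k\ge0}F_k$ is an orthogonal sum of complex subspaces of $L^2$, called blocks. For some $k_*\ge2$ we have $F_k=E_k$ if $k\ge k_*$, and $F_k=0$ if $2\le k<k_*$. The blocks $F_0,F_1$ are invariant under $K$, which has disjoint spectra on them.

{\bf(H2)} $\Omega_0$ is a fixed self-adjoint operator on $\cH$ that commutes with $K$, and $\Omega_0-K^2\in\Psi^0$. It vanishes on $F_0$. For some $c>0$ it is $\ge c$ on the other blocks, and its spectra on distinct blocks are at distance $\ge c$.

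{\bf(H3)} There are $\kappa\in\Z^d$ and a unitary group $G_t$ on $\cH$ that commutes with $K$ and $\Omega_0$. On $F_0$ we have $G_t=e^{\ii tP}$ with $P>0$.

\smallskip
Operators on $\cH$ are extended by zero to the finite dimensional space $\cH^\perp$. A function $h(\vp)$ or an operator $A(\vp)$ is \emph{equivariant} if
\[
h(\vp+t\kappa)=G_th(\vp),\qquad A(\vp+t\kappa)=G_tA(\vp)G_{-t}.
\]

\begin{lemma}\label{lem:sym}
The average over $\T^d$ of an equivariant function has no component in $F_0$. The average of an equivariant operator has no antilinear part from $F_0$ to $F_0$.
\end{lemma}

\begin{proof}
The group $e^{\ii tP}$ has no nonzero fixed vector. An antilinear map commuting with it sends $\ker(P-p)$ to $\ker(P+p)$, which is zero for $p>0$.
\end{proof}

We fix $\gamma\in(0,1)$ and an integer $\tau\ge1$, on which constants may depend. We assume that on $\cP$
\begin{equation}\label{dio}
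|\om\cdot l|\ge\gamma\jb l^{-\tau}\qquad\text{for all }l\ne0 .
\end{equation}
Thus $(\od)^{-1}$ loses $2\tau+1$ derivatives on functions of mean zero. We study
\begin{equation}\label{L}
\cL_A=\od+\ii(\Omega_0+A(\vp)),
\end{equation}
where $A\in C^\infty(\T^d;\Psi^0_\R)$ acts on $\cH$ and is symmetric and equivariant. With $\pi_0$ the orthogonal projector on $F_0$, we put
\[
A^\flat=\pi_0\widehat A(0)\pi_0+(1-\pi_0)\widehat A(0)(1-\pi_0).
\]
A \emph{normal form} is a complex linear self-adjoint operator $Z$, independent of $\vp$, that preserves each block, commutes with $G_t$, and differs from $\Omega_0$ by a bounded operator.

Let $\Lambda=\jb k$ on $F_k$, and let $r=2\tau$. We introduce Banach spaces $\cB$ and $\cR$ of real linear operators on $\cH$, with norms
\[
\|S\|_\cB=\|\Lambda^rS\Lambda^{-r}\|+\|\Lambda^{-r}S\Lambda^r\|,\qquad\|R\|_\cR=\|\Lambda^rR\Lambda^r\|_{HS}.
\]
Here $\|\cdot\|$ is the operator norm on $L^2$. The space $\cB$ is an algebra, and $\cR$ is a bimodule over it. Moreover $\Psi^0_\R\subset\cB$, and $\Psi^{-q}_\R\subset\cR$ for $q=2r+n$.

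\section{Regularization procedure}\label{sec:reg}

\begin{theorem}[Regularization]\label{thm:reg}
There are a continuous seminorm $\cN$ on $\Psi^0_\R$ and $\sigma_0>0$ with the following property. If $|A|_{\sigma_0,\cN}\le1$, there is an invertible equivariant $\Phi_1(\vp)$ such that
\[
\Phi_1\cL_A\Phi_1^{-1}=\od+\ii Z_0+R_0(\vp).
\]
Here $Z_0$ is a normal form, $R_0$ is Hamiltonian and equivariant, and for all $s\ge0$
\begin{align}
|\Phi_1^{\pm1}-1|_{s,\cB}+|R_0|_{s,\cR}&\lesssim_s|A|_{s+\sigma_0,\cN},\label{reg1}\\
\|Z_0-\Omega_0\|+\|R_0^\flat\|_\cR&\lesssim\cN(A^\flat)+|A|^2_{\sigma_0,\cN}.\label{reg2}
\end{align}
\end{theorem}

The following notion keeps track of the estimates. Let $B(\vp)$ be an operator constructed from $A$, with values in $\Psi^m_\R$, $\cB$ or $\cR$. We say that it is \emph{controlled} in that space if $B=B_1+B_2$, where:
\begin{itemize}
\item $A\mapsto B_1$ is linear and commutes with $\flat$;
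\item for each continuous seminorm $\cN'$ of the space there are $\cN,\sigma$ such that, if $|A|_{\sigma,\cN}\le1$, then for all $s\ge0$
\[
|B_1|_{s,\cN'}\lesssim_s|A|_{s+\sigma,\cN},\qquad|B_2|_{s,\cN'}\lesssim_s|A|_{\sigma,\cN}|A|_{s+\sigma,\cN}.
\]
\end{itemize}
This property is preserved by $(\od)^{\pm1}$, by averaging in $\vp$, and by continuous linear maps that commute with $\flat$. All linear maps used below are of this kind, because $K$, $\Omega_0$ and $\ii$ commute with $\pi_0$. By \eqref{tame}, the property is also preserved by continuous bilinear maps, and by $S\mapsto e^S-1$ in $\cB$.

\subsection{Conjugation rule}
We consider operators
\begin{equation}\label{form}
\od+\ii\Omega_0+W+R,
\end{equation}
where $W$ and $R$ are Hamiltonian, equivariant, and controlled in $\Psi^0_\R$ and $\cR$ respectively. Initially $W=\ii A$ and $R=0$. In the rest of this section, ``of order $m$'' means controlled in $\Psi^m_\R$.

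\begin{lemma}\label{lem:conj}
Let $S$ be Hamiltonian, equivariant and of order $0$. Suppose that $Y=-\od S+[S,\ii\Omega_0+W]$ is of order $0$. Suppose also that $S$ is of order $-1$, or that $S$ and $W$ are complex linear. Then conjugation by $e^S$ preserves the form \eqref{form} and replaces $W$ by
\[
W_+=W+\sum_{j=0}^{q-1}\frac{\ad_S^jY}{(j+1)!}.
\]
\end{lemma}

\begin{proof}
Taylor's formula gives the new remainder
\[
R_+=e^SRe^{-S}+\int_0^1\frac{(1-t)^q}{q!}\,e^{tS}(\ad_S^qY)e^{-tS}\,dt .
\]
In both cases $\ad_S$ lowers the order by at least one. So $\ad_S^qY$ is controlled in $\cR$, and the bimodule property concludes the proof.
\end{proof}

\subsection{Removal of the antilinear part}

\begin{lemma}\label{lem:anti}
If the antilinear part $W^-$ of $W$ is of order $m\le0$, one conjugation lowers its order to $m-1$.
\end{lemma}

\begin{proof}
Take $S=-\frac\ii2K^{-1}W^-K^{-1}$, which is of order $m-2$. It is Hamiltonian, since multiplication by $\ii$ preserves the symmetry of an antilinear operator. As $S$ is antilinear,
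\[
[S,\ii K^2]=-\ii(SK^2+K^2S)=-\tfrac12\big(K^{-1}W^-K+KW^-K^{-1}\big).
\]
The operator $K$ and its complex conjugate have the same principal symbol. So the right side equals $-W^-$ up to order $m-1$. All other terms of $W_+-W$ are of order $m-2$.
\end{proof}

\subsection{Averaging and time elimination}

\begin{lemma}\label{lem:ave}
Let $W=\ii Z+W'$ be complex linear. Suppose that $Z$ is self-adjoint, of order $0$, independent of $\vp$ and commutes with $K$, and that $W'$ is of order $m\le0$. Then two conjugations give an operator of the same type with $W'$ of order $m-1$.
\end{lemma}

\begin{proof}
Put
\[
W''=\frac1{2\pi}\int_0^{2\pi}e^{\ii tK}W'e^{-\ii tK}dt,\qquad B=W'-W'',\qquad B'=\frac1{2\pi}\int_0^{2\pi}t\,e^{\ii tK}Be^{-\ii tK}dt .
\]
Then $[W'',K]=0$, and integration by parts gives $\ii[K,B']=B$. The operator $S=\frac14(B'K^{-1}+K^{-1}B')$ is of order $m-1$, and
\[
[S,\ii K^2]=-\tfrac14\big(KBK^{-1}+2B+K^{-1}BK\big).
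\]
This equals $-B$ up to order $m-1$. By Lemma \ref{lem:conj}, conjugation by $e^S$ turns $W$ into $\ii Z+W''$ up to order $m-1$.

Next take $S=(\od)^{-1}(W''-\widehat{W''}(0))$, which is of order $m$. It commutes with $K^2$. Hence $Y=-\od S$ up to order $m-1$, and $\ad_S^jY$ is of order $m-1$ for $j\ge1$. The result is $\ii Z+\widehat{W''}(0)$ up to order $m-1$. Both generators are skew-adjoint and equivariant.
\end{proof}

\subsection{Proof of Theorem \ref{thm:reg}}
Apply Lemma \ref{lem:anti} $q$ times and move the remaining antilinear part into $R$. Then apply Lemma \ref{lem:ave} $q$ times, starting with $Z=0$, and move the remaining $W'$ into $R$. Put $Z_0=\Omega_0+Z$. It commutes with $K$, so it preserves the blocks by (H1).

The operators $Z$, $R_0$ and $\Phi_1^{\pm1}-1$ are controlled, which gives \eqref{reg1}. Since $Z=Z^\flat$, the linear parts of $Z$ and $R_0^\flat$ depend only on $A^\flat$. This gives \eqref{reg2}.\qed

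\section{KAM reducibility}\label{sec:kam}

For a normal form $Z$, let $\Sigma_k(Z)$ consist of $0$ and the eigenvalues of $Z$ on $F_k$. We use the Melnikov conditions
\begin{equation}\label{mel}
|\om\cdot l+\mu\pm\mu'|\ge\frac{\gamma}{(\jb l\jb k\jb{k'})^{\tau}}\qquad
\begin{aligned}&\text{for all }l\ne0,\ k,k'\ge0,\\&\mu\in\Sigma_k(Z),\ \mu'\in\Sigma_{k'}(Z).\end{aligned}
\end{equation}

\begin{theorem}[Reducibility]\label{thm:kam}
Let $\cN$ be as in Theorem \ref{thm:reg}. There are $\sigma_1,\e_*>0$ such that the following holds if $|A|_{\sigma_1,\cN}\le\e_*$. Put $\eta=\cN(A^\flat)+|A|_{\sigma_1,\cN}^2$.

$(i)$ There are closed sets $\cP=\cP_0\supset\cP_1\supset\cdots$ and normal forms $Z_\nu$, defined on $\cP_\nu$, with
\begin{equation}\label{Znu}
\|Z_0-\Omega_0\|\lesssim\eta,\qquad\|Z_{\nu+1}-Z_\nu\|\lesssim2^{-\nu}\eta .
\end{equation}
The set $\cP_{\nu+1}$ consists of the points of $\cP_\nu$ at which $Z_\nu$ satisfies \eqref{mel}.

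$(ii)$ On $\cP_\infty=\bigcap\cP_\nu$ there is an invertible equivariant $\Phi(\vp)$ such that, with $Z_\infty=\lim Z_\nu$,
\begin{equation}\label{red}
\Phi\cL_A\Phi^{-1}=\od+\ii Z_\infty,\qquad|\Phi^{\pm1}-1|_{s,\cB}\lesssim_s|A|_{s+\sigma_1,\cN}\quad(s\ge0).
\end{equation}

$(iii)$ On $\cP_\infty$ the flow of $\dot w+\ii(\Omega_0+A(\vp+\om t))w=0$ is bounded in $H^s$, uniformly in $t$ and $\vp$, for each $s\ge0$.

At each point of $\cP$ the construction depends only on the values of $\om$ and $A$ at that point.
\end{theorem}

\subsection{The KAM step}
In this section we write $|R|_s=|R|_{s,\cR}$ and $a=6\tau+1$. Let $\Pi_N$ be the truncation to the harmonics $|l|\le N$. Let $[R]$ be the complex linear block diagonal part of $\widehat R(0)$.

\begin{lemma}[Homological equation]\label{lem:hom}
Let $Z$ be a normal form satisfying \eqref{mel} and $\|Z-\Omega_0\|\le c/4$. Let $R$ be Hamiltonian and equivariant, and let $N\ge1$. Then
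\[
\od S+[\ii Z,S]=\Pi_NR-[R]
\]
has a Hamiltonian equivariant solution with $|S|_{s,\cB}\lesssim N^a|R|_s$.
\end{lemma}

\begin{proof}
The equation decouples in the harmonic $l$ and the pair of blocks $(k,k')$. Consider the complexified space of real linear maps $F_{k'}\to F_k$, with the Hilbert--Schmidt norm. The left side acts on it as a skew-adjoint operator, whose eigenvalues have moduli $|\om\cdot l\pm\mu\pm\mu'|$. This operator has Lipschitz constant $\lesssim\jb l$. If the moduli are at least $\delta\in(0,1]$, the resolvent identity bounds the norm of the inverse, Lipschitz part included, by $C\jb l\delta^{-2}$.

For $l=0$, hypothesis (H2) gives moduli $\ge c/2$, with two exceptions. The first is the complex linear part with $k=k'$, which has been subtracted. The second is the antilinear part with $k=k'=0$, which vanishes by Lemma \ref{lem:sym}. We set these components of $S$ equal to zero.

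Let $0<|l|\le N$ and $k\ne k'$. The eigenvalues on $F_k$ are $(k+\alpha_0)^2+O(1)$. So either all moduli are $\ge1$, or $k+k'\lesssim N$. In both cases the inverse has norm $\lesssim N^a$.

If $0<|l|\le N$ and $k=k'$, the inverse has norm $\lesssim N^{2\tau+1}\jb k^{4\tau}$. On such a block the weight in $\cR$ is $\jb k^{2r}=\jb k^{4\tau}$, while the weight in $\cB$ is $1$.

Summing squares over $(k,k')$, and then summing over $l$, gives the estimate. The solution is Hamiltonian and equivariant by uniqueness.
\end{proof}

Conjugation of $\od+\ii Z+R$ by $e^S$ gives $\od+\ii Z_++R_+$, where $\ii Z_+=\ii Z+[R]$ and
\[
R_+=(1-\Pi_N)R+R',\qquad R'=\sum_{j\ge1}\frac{\ad_S^jR}{j!}+\sum_{j\ge1}\frac{\ad_S^j([R]-\Pi_NR)}{(j+1)!}.
\]
If $N^a|R|_0\le1$, then \eqref{tame} gives
\begin{equation}\label{quad}
|R'|_s\lesssim_sN^a|R|_0|R|_s .
\end{equation}

\subsection{Iteration and convergence}

\begin{proof}[Proof of Theorem \ref{thm:kam}]
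Start from Theorem \ref{thm:reg} and iterate the step above with $N_\nu=2^{(3/2)^\nu}$. Take $\sigma_1=\sigma_0+5a$, so that $\delta:=|R_0|_{5a}\lesssim|A|_{\sigma_1,\cN}$. We claim that, for small $\delta$,
\[
|R_\nu|_0\le2^{3a}\delta N_\nu^{-3a},\qquad|R_\nu|_{5a}\le2\delta .
\]
This holds for $\nu=0$. Assume it up to the index $\nu$. By \eqref{quad},
\[
|R_{\nu+1}|_s\le(1+C_s\delta N_\nu^{-2a})|R_\nu|_s .
\]
Taking products gives the second bound, and also $|R_{\nu+1}|_s\lesssim_s|R_0|_s$ for every $s$. Moreover $|R_{\nu+1}|_0\le(2\delta+C\delta^2)N_\nu^{-5a}$, which gives the first bound.

We have $\|[R_0]\|\lesssim\|R_0^\flat\|_\cR\lesssim\eta$. Since $(1-\Pi_N)R$ has mean zero, \eqref{quad} gives $\|[R_{\nu+1}]\|\lesssim\delta^2N_\nu^{-5a}$. This proves \eqref{Znu}, and it keeps Lemma \ref{lem:hom} applicable at each step. The sets $\cP_\nu$ are closed because eigenvalues are continuous.

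The numbers $x_\nu=N_\nu^{3a}|R_\nu|_s$ satisfy
\[
x_{\nu+1}\le C_sN_\nu^{-a/2}\big(|R_0|_{s+5a}+x_\nu\big).
\]
Hence $x_\nu\lesssim_s|R_0|_{s+5a}$, and $|S_\nu|_{s,\cB}\lesssim_sN_\nu^{-2a}|R_0|_{s+5a}$. By \eqref{tame}, the products $e^{S_\nu}\cdots e^{S_0}\Phi_1$ and their inverses converge, with the bound in \eqref{red}. Elements of $\cB$ are bounded on $L^2$ and $H^2$, so the conjugation identity passes to the limit.

That identity reads
\[
\ii Z_\infty\Phi=\Phi\,\ii(\Omega_0+A)-(\od\Phi).
\]
Suppose that $\Phi\in C^\infty(\T^d;\mathcal L(H^{2j}))$. The right side is then smooth with values in $\mathcal L(H^{2j+2},H^{2j})$. Since $Z_\infty-K^2$ is bounded and block diagonal, we get $\Phi\in C^\infty(\T^d;\mathcal L(H^{2j+2}))$. The same induction applies to $\Phi^{-1}$. Finally $e^{-\ii tZ_\infty}$ is unitary on each block, which proves $(iii)$.
\end{proof}

\begin{corollary}\label{cor:inv}
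There is $\sigma_2\ge\sigma_1$ with the following property. In addition to the hypothesis of Theorem \ref{thm:kam}, let $B_s\ge1$ be increasing, with $B_{s_0+2}\lesssim1$ and
\begin{equation}\label{Bs}
|A|_{s+\sigma_2,\cN}\lesssim_sB_s,\qquad\|Ah\|_s\lesssim_s\|h\|_s+B_s\|h\|_{s_0}\qquad(s\ge s_0).
\end{equation}
Then on $\cP_\infty$ the operator $\cL_A$ is invertible on smooth equivariant functions with values in $\cH$, and
\[
\|\cL_A^{-1}g\|_s\lesssim_s\|g\|_{s+\sigma_2}+B_s\|g\|_{\sigma_2}\qquad(s\ge s_0+2).
\]
\end{corollary}

\begin{proof}
The limit $Z_\infty$ satisfies \eqref{mel}. A divisor $\om\cdot l+\mu$ with $\mu$ an eigenvalue on $F_k$ can be small only if $k^2\lesssim\jb l$. So it has modulus $\gtrsim\jb l^{-2\tau}$, unless $l=0$ and $k=0$. That component is absent by Lemma \ref{lem:sym}. By \eqref{red} there is a unique equivariant solution $h$ of $\cL_Ah=g$. For some fixed $\sigma'$, and provided $\sigma_2\ge\sigma'$, it satisfies
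\[
|h|_{s,L^2}\lesssim_s\|g\|_{s+\sigma'}+B_s\|g\|_{\sigma'} .
\]
The equation gives $K^2h=\ii(\od h-g)-(\Omega_0-K^2+A)h$. Hence $h$ is smooth, and
\[
\|h\|_s\lesssim_s|h|_{s,L^2}+\|K^2h\|_{s-2}\lesssim_s|h|_{s,L^2}+\|g\|_s+\|h\|_{s-1}+B_s\|h\|_{s_0}.
\]
For $s=s_0+2$ we absorb the last two terms by interpolation with $\|h\|_0$. This bounds $\|h\|_{s_0}$. For general $s$ we then absorb $\|h\|_{s-1}$ in the same way.
\end{proof}

\section{Approximate tori near a plane wave}\label{sec:plane}

\subsection{Reduction of the gauge symmetry}
After dividing $u$ by $\sqrt{\mathfrak m}$, equation \eqref{nls} becomes
\[
\ii\pa_tu=\nabla H(u),\qquad H(u)=\tfrac12(\Delta u,u)+\tfrac\rho4\int|u|^4,
\]
and we work at mass $1$. Write $u=e^{-\ii\theta}(v_0+v)$, where $v$ has mean zero and $v_0=(1-\|v\|_{L^2}^2)^{1/2}$. Separating the mean from the rest, we obtain the equivalent system
\begin{equation}\label{reduced}
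\ii\pa_tv=\nabla_v\big[H(v_0+v)\big],\qquad\dot\theta=v_0^{-1}\big(\nabla H(v_0+v),1\big).
\end{equation}
Up to a constant, and with $L^2$ norms,
\begin{equation}\label{expand}
\begin{aligned}
H(v_0+v)={}&\tfrac12(\Delta v,v)+\rho\|\re v\|^2+\rho v_0\int|v|^2\re v\\
&+\rho\Big(\tfrac14\int|v|^4-\tfrac14\|v\|^4-\|v\|^2\|\re v\|^2\Big).
\end{aligned}
\end{equation}
The map $v=\mathfrak Bz$ of \eqref{bogo} is symplectic, belongs to $\Psi^0_\R$ and commutes with rotations. It transforms \eqref{expand} into
\[
\tfrac12(\Omega z,z)+N(z),\qquad\Omega=\sqrt{\Delta(\Delta+2\rho)}\in K^2+\Psi^0,\qquad N=O(z^3).
\]
An invariant torus is a function $z(\vp,x)$, of mean zero in $x$, that solves
\begin{equation}\label{F}
\mathcal F(z):=\od z+\ii\Omega z+\ii\nabla N(z)=0 .
\end{equation}

Let $L=-\ii(x_1\pa_2-x_2\pa_1)$ and $\kappa=(k_1,\dots,k_d)$. The eigenvalues of $L$ on $E_k$ are integers in $[-k,k]$. The eigenvalue $k$ is simple, with eigenfunction $Y_k$. We solve \eqref{F} among the functions that are equivariant in the sense $z(\vp+t\kappa)=e^{-\ii tL}z(\vp)$. The map $\mathcal F$ preserves this class.

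\subsection{Formal solutions}
The following lemma is proved in the appendix. Note that $\mu_0=0$.

\begin{lemma}\label{lem:nr}
There is $\tau_0=\tau_0(d)\ge2$ such that for almost every $\rho>-n/2$ there is $\gamma_0\in(0,1)$ with
\[
|\bar\om\cdot l\pm\mu_k\pm\mu_{k'}|\ge\gamma_0\jb l^{-\tau_0}\qquad(l\in\Z^d,\ k,k'\ge0),
\]
unless the expression is zero as a formal combination of $\mu_1,\mu_2,\dots$
\end{lemma}

For $\zeta\in\C^d$ we put $I_j=|\zeta_j|^2$.

\begin{lemma}\label{lem:formal}
Let $\rho$ be as in Lemma \ref{lem:nr}, and let $J\ge3$. There are a polynomial $z(\zeta,\bar\zeta)=\sum_j\zeta_jY_{k_j}+O(|\zeta|^2)$ and a real polynomial $\om(I)=\bar\om+\mathsf TI+O(|I|^2)$ such that
\[
\sum_j\om_j(I)\big(\zeta_j\pa_{\zeta_j}-\bar\zeta_j\pa_{\bar\zeta_j}\big)z-\Omega z-\nabla N(z)=O(|\zeta|^{J+1})\quad\text{in }C^\infty(\Sp^n).
\]
The coefficient of $\zeta^a\bar\zeta^b$ in $z$ lies in $\ker(L-\kappa\cdot(a-b))$. The matrix $\mathsf T$ does not depend on $J$.
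\end{lemma}

\begin{proof}
Let $V_l$ be the space of mean zero polynomials in $x_1,\ii x_2,x_3,\dots,x_{n+1}$, with real coefficients, that lie in $\ker(L-\kappa\cdot l)$. It is invariant under the spectral projectors of $\Delta$. We require the coefficient of $\zeta^a\bar\zeta^b$ to lie in $V_{a-b}$. The Taylor coefficients of $\nabla N(z)$ then have the same property. Indeed they are obtained by products, complex conjugation, real functions of $\Delta$ and integration over the sphere.

We argue by induction on the degree. On the coefficient of $\zeta^a\bar\zeta^b$, the linear part of the equation acts as $\bar\om\cdot(a-b)-\Omega$. By Lemma \ref{lem:nr} this is invertible on $V_{a-b}$, unless $a-b$ is a basis vector $e_j$. In that case its kernel is $V_{e_j}\cap E_{k_j}=\R Y_{k_j}$, and we invert it on the orthogonal complement. The remaining error has the form $c\,I^b\zeta_jY_{k_j}$ with $c\in\R$. We remove it by adding $-cI^b$ to $\om_j$.
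\end{proof}

\subsection{The twist condition}

\begin{lemma}\label{lem:twist}
If the degrees are lacunary, then $\det\mathsf T\ne0$ for almost every $\rho>-n/2$.
\end{lemma}

\begin{proof}
The matrix $\mathsf T$ is determined by the terms of degree at most three, which involve finitely many eigenspaces. So it is a meromorphic function of $\rho$ on $(-n/2,\infty)$, and it suffices to study it as $\rho\to0$.

At $\rho=0$ the divisors of degree two are $\sum_jl_j\lambda_{k_j}-\lambda_k$, where $k\ge1$ and $l$ is $0$, $\pm(e_i+e_j)$ or $e_i-e_j$. They are negative if $l=0$, if $l=-e_i-e_j$, or if $l=e_i-e_j$ with $i<j$. For $l=e_i+e_j$, only degrees $k\ge k_i+k_j$ occur in $V_l$, so $\lambda_k>\lambda_{k_i}+\lambda_{k_j}$. For $l=e_i-e_j$ with $i>j$ they are nonzero provided that
\[
\lambda_{k_i}-\lambda_{k_i-1}=2k_i+n-2>\lambda_{k_j}.
\]
This is our first requirement on the degrees. Since $N=O(\rho)$, the quadratic part of $z$ is then $O(\rho)$, and it contributes $O(\rho^2)$ to $\mathsf T$.

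The gradient of the quartic part of \eqref{expand} is the mean zero part of
\[
\rho\big(|v|^2v-\|v\|^2v-2\|\re v\|^2v-2\|v\|^2\re v\big).
\]
We insert $v=\sum\zeta_jY_{k_j}$ and use $\mathfrak B=1+O(\rho)$. This gives
\[
\mathsf T_{ij}=\rho\,\mathsf T^0_{ij}+O(\rho^2),\qquad\mathsf T^0_{ij}=(2-\delta_{ij})\int|Y_{k_i}|^2|Y_{k_j}|^2-3 .
\]
For $j<i$ we have $|\mathsf T^0_{ij}|\le2\|Y_{k_j}\|^2_{L^\infty}+3$, whatever the value of $k_i$. On the other hand $\mathsf T^0_{ii}\to\infty$ as $k_i\to\infty$, because the probability densities $|Y_k|^2$ concentrate on a great circle, which is a null set. So if the leading minor of $\mathsf T^0$ of size $i-1$ is nonzero, the minor of size $i$ is nonzero for all large $k_i$. This is our second requirement, and it gives $\det\mathsf T\not\equiv0$.
\end{proof}

From now on $\rho$ satisfies the conclusions of Lemmata \ref{lem:nr} and \ref{lem:twist}. For $\xi\in[1,2]^d$ we substitute $\zeta_j=\e\sqrt{\xi_j}e^{-\ii\vp_j}$ in Lemma \ref{lem:formal}. We obtain an equivariant function $z^0$ and a frequency $\om$ with
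\begin{equation}\label{z0}
z^0=\e z^{(1)}+\e^2z^{(2)}+O(\e^3),\quad\om=\bar\om+\e^2\mathsf T\xi+O(\e^4),\quad\mathcal F(z^0)=O(\e^{J+1}).
\end{equation}
These expansions hold with all derivatives in $(\vp,x,\xi)$. Under the shift $\vp\mapsto\vp+(\pi,\dots,\pi)$, the function $z^{(1)}$ is odd and $z^{(2)}$ is even.

\section{The linearized equation}\label{sec:newton}

Let $\xi:\cP\to[1,2]^d$ be $1$-Lipschitz, and assume \eqref{dio}. Let $z$ be smooth and equivariant, with
\begin{equation}\label{near}
\|z-z^0\|_\sigma\le\e^\sigma .
\end{equation}
Here $\sigma$ is an integer, large compared with the finitely many losses of derivatives and negative powers of $\e$ met in this section. These losses do not depend on $J$. We assume that $J\ge\sigma$ and that $\e$ is small. Put
\[
\cL=d\mathcal F(z)=\od+\ii\big(\Omega+\nabla^2N(z)\big).
\]

\subsection{The normal operator}
Let $X(\vp):\C^d\to L^2$ be the complex linear map with columns $X_j=\pa_{\vp_j}z$. Its Gram matrix is $\Gamma=X^*X=\e^2({\rm diag}\,\xi+O(\e))$. Let $\cH$ be the complex orthogonal complement of $1,Y_{k_1},\dots,Y_{k_d}$, and let $X_\perp=O(\e^2)$ be the projection of $X$ on $\cH$. On $\cH$ we define
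\begin{equation}\label{U}
U=(1-X\Gamma^{-1}X^*)(1-X_\perp\Gamma^{-1}X_\perp^*)^{-1/2}.
\end{equation}
Then $U^*U=1$ and $X^*U=0$. By counting codimensions, $U$ maps $\cH$ onto the mean zero functions orthogonal to the range of $X$. Hence every mean zero function $h$ can be written
\begin{equation}\label{dec}
h=X\Gamma^{-1}\big(\mathsf a(h)+\ii\,\mathsf b(h)\big)+UU^*h,\quad\mathsf a_j(h)=(h,X_j),\quad\mathsf b_j(h)=(h,\ii X_j).
\end{equation}

Let $F_0=\bigoplus_j(E_{k_j}\cap\cH)$ and $k_*=k_d+1$. Let $F_1$ be the sum of the $E_k$ with $1\le k<k_*$ and $k\notin\{k_1,\dots,k_d\}$. We define $\Theta(\vp)$, $\Omega_0$ and $G_t$ by
\[
\begin{array}{llll}
\Theta=e^{-\ii\vp_j},&\Omega_0=0,&G_t=e^{\ii t(k_j-L)}&\text{ on }E_{k_j}\cap\cH,\\[2pt]
\Theta=1,&\Omega_0=\Omega,&G_t=e^{-\ii tL}&\text{ on }\cH\ominus F_0 .
\end{array}
\]
Since $Y_{k_j}$ has been removed, $k_j-L\ge1$ on $E_{k_j}\cap\cH$. So (H1)--(H3) hold. Moreover $\Theta^{-1}$ turns equivariance for $e^{-\ii tL}$ into equivariance for $G_t$.

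\begin{lemma}\label{lem:normal}
The operator $\Theta^{-1}U^*\cL U\Theta$ has the form \eqref{L}, with
\[
|A|_{\sigma_1,\cN}\lesssim\e,\qquad\cN(A^\flat)\lesssim\e^2 .
\]
The hypotheses of Corollary \ref{cor:inv} hold with $B_s=1+\e^{-1}\|z\|_{s+\sigma'}$, for some fixed $\sigma'$.
\end{lemma}

\begin{proof}
We have $U^*\cL U=\od+\ii(\Omega+A')$, where
\[
A'=U^*\nabla^2N(z)U+(U^*\Omega U-\Omega)-\ii U^*(\od U).
\]
This operator is symmetric because $U^*U=1$. The operator $A$ is $\Theta^{-1}A'\Theta$ plus the constants $\mu_{k_j}-\om_j=O(\e^2)$ on the spaces $E_{k_j}\cap\cH$. It is equivariant by construction.

By \eqref{expand}, $\nabla^2N(z)$ is built from $\mathfrak B$, multiplication operators and finite rank operators. Their coefficients and kernels are polynomials in $v,\bar v$, multiplied by smooth functions of integrals of such polynomials. By \eqref{U}, $U-1$ has finite rank. Its kernel is bilinear in the columns of $\e^{-1}X$ and $\e^{-1}X_\perp$, with coefficients that are smooth functions of their Gram matrices. A given seminorm of any of these operators involves a fixed number of $x$-derivatives of $z$. So Moser's estimates give \eqref{Bs} and $|A|_{\sigma_1,\cN}\lesssim\e$. Also $B_{s_0+2}\lesssim1$ by \eqref{near}.

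It remains to examine the terms of order $\e$. That of $\nabla^2N(z)$ is linear in $z^{(1)}$. Since $U=1-X\Gamma^{-1}X_\perp^*+O(\e^2)$, that of $U$ is bilinear in $z^{(1)}$ and $z^{(2)}$. Both are odd under the shift by $(\pi,\dots,\pi)$. This shift multiplies $\Theta$ by $-1$ on $F_0$ and by $1$ on $\cH\ominus F_0$. So at order $\e$ both $\pi_0A\pi_0$ and $(1-\pi_0)A(1-\pi_0)$ are odd, and they have mean zero.
\end{proof}

Thus Theorem \ref{thm:kam} applies, with $\eta\lesssim\e^2$. On $\cP_\infty$ the operator $U^*\cL U$ has a tame inverse on equivariant functions.

\subsection{An approximate inverse}
Since $\Omega+\nabla^2N(z)$ is symmetric,
\begin{equation}\label{wronski}
\od(h,\ii h')=(\cL h,\ii h')+(h,\ii\cL h').
\end{equation}
Differentiating \eqref{F} gives $\cL X_j=\mathcal E_j:=\pa_{\vp_j}\mathcal F(z)$. The entry $\im\Gamma_{jk}=(X_k,\ii X_j)$ has mean zero, by integration by parts. So \eqref{wronski} gives
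\begin{equation}\label{iso}
\im\Gamma_{jk}=(\od)^{-1}\big[(\mathcal E_k,\ii X_j)+(X_k,\ii\mathcal E_j)\big].
\end{equation}
Also $\mathsf b_j(\mathcal F(z))=\sum_k\om_k\im\Gamma_{jk}+\pa_{\vp_j}\big[\frac12(\Omega z,z)+N(z)\big]$. Hence $\mathsf b(\mathcal F(z))$ has mean zero.

\begin{proposition}\label{prop:newton}
Let $g$ be smooth, equivariant and of mean zero in $x$, and suppose that $\mathsf b(g)$ has mean zero in $\vp$. On $\cP_\infty$ there is an equivariant $h$ such that, for $s\ge s_0$,
\begin{equation}\label{newton}
\begin{aligned}
\|h\|_s&\lesssim_s\e^{-\sigma}\big(\|g\|_{s+\sigma}+\|z\|_{s+\sigma}\|g\|_\sigma\big),\\
\|\cL h-g\|_{s_0}&\lesssim\e^{-\sigma}\|\mathcal F(z)\|_\sigma\|g\|_\sigma .
\end{aligned}
\end{equation}
\end{proposition}

\begin{proof}
For $\beta_0\in\R^d$ put
\begin{equation}\label{h1}
\begin{gathered}
\beta=\beta_0+(\od)^{-1}\mathsf b(g),\qquad w=(U^*\cL U)^{-1}U^*\big(g-\cL(\ii X\Gamma^{-1}\beta)\big),\\
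h_1=\ii X\Gamma^{-1}\beta+Uw,\qquad g_1=\cL h_1-g .
\end{gathered}
\end{equation}
Then $U^*g_1=0$ and $\mathsf b(h_1)=\beta$. By \eqref{wronski}, $\mathsf b_j(g_1)=-(h_1,\ii\mathcal E_j)$. Let $y=\re(\Gamma^{-1})\,\mathsf a(g_1)$.

Suppose that $\beta_0$ is chosen so that $y$ has mean zero. Put $\alpha=-(\od)^{-1}y$ and $h=h_1+X\alpha$. By \eqref{dec},
\[
\cL h-g=\sum_j\alpha_j\mathcal E_j+\ii X\big(\im(\Gamma^{-1})\,\mathsf a(g_1)+\Gamma^{-1}\mathsf b(g_1)\big).
\]
By \eqref{iso}, each term on the right contains a factor $\mathcal E_j$. The mean of $y$ has the form $\mathsf M\beta_0+y_0(g)$. Once we know that $\mathsf M^{-1}$ is bounded, \eqref{newton} follows from Corollary \ref{cor:inv} and Moser's estimates. All the operations above preserve equivariance.

To compute $\mathsf M$, we write $\approx$ for equality up to $O(\e^{\sigma-C})$ in a fixed Sobolev norm, where $C$ is independent of $\sigma$. By \eqref{z0}, \eqref{near} and \eqref{iso}, we have $\mathcal E_j\approx0$ and $\im\Gamma\approx0$. Let $h^j=\pa_{I_j}z^0$, where $I=\e^2\xi$. Differentiating \eqref{z0} gives
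\[
\cL h^j\approx-X\pa_{I_j}\om .
\]
By \eqref{wronski}, $\od\mathsf b(h^j)\approx0$. So $\mathsf b(h^j)\approx\beta^j$ for a constant vector $\beta^j$. The leading term of $z^0$ gives $\beta^j=\frac12e_j+O(\e)$. By \eqref{dec},
\[
h^j\approx X\alpha^j+\ii X\Gamma^{-1}\beta^j+Uw^j,
\]
with $\alpha^j$ real and $w^j=U^*h^j$. Consequently
\[
\cL\big(\ii X\Gamma^{-1}\beta^j+Uw^j\big)\approx-X\big(\pa_{I_j}\om+\od\alpha^j\big).
\]
Applying $(U^*\cL U)^{-1}U^*$, we see that $w^j\approx w$, where $w$ is given by \eqref{h1} with $g=0$ and $\beta_0=\beta^j$. For this choice, $y\approx-\pa_{I_j}\om-\od\alpha^j$. Taking means, we obtain $\mathsf M\beta^j\approx-\pa_{I_j}\om$. So $\mathsf M=-2\mathsf T+O(\e)$, which has a bounded inverse by Lemma \ref{lem:twist}.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:zoll}}\label{sec:proof}

We treat the two theorems together, with $\tau$ an integer larger than $2(n+d)+6\tau_0+4$.

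For Theorem \ref{thm:main} we take $\gamma=\gamma_0/2$, $J=30\sigma$ and $M_0=\e^{-1}$.

For Theorem \ref{thm:zoll} we fix any $\gamma\in(0,1)$ and put
\[
\om=\xi,\qquad z^0=0,\qquad\mathcal F(z)=\od z+\ii(\Delta+V)z+\ii\e\nabla_uf(\vp,x,z).
\]
Hypotheses (H1)--(H3) hold with $\cH=L^2$, $\Omega_0=\Delta+V$, $\kappa=0$, $G_t=1$, $F_0=0$ and $F_1=\bigoplus_{k<k_*}E_k$, for $k_*$ large. The operator $d\mathcal F(z)$ has the form \eqref{L}, with $A=\e\nabla_u^2f(\vp,x,z)$. If $\|z\|_\sigma\le1$ and $\sigma$ is large, Theorem \ref{thm:kam} and Corollary \ref{cor:inv} apply, with $\eta\lesssim\e$. Here we take $M_0=\e^{-1/(31\sigma)}$.

In both cases we may assume $\sigma\ge s_0+5$, and for small $\e$ we have $\|\mathcal F(z^0)\|_{s_0}\le M_0^{-30\sigma}$. Whenever $\|z-z^0\|_\sigma\le M_0^{-\sigma}$, the estimates \eqref{newton} hold for $g=-\mathcal F(z)$, with $M_0^\sigma$ in place of $\e^{-\sigma}$. For such $z$ and for small $\|h\|_{s_0}$, Moser's estimates give
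\begin{equation}\label{moser}
\begin{gathered}
\|\mathcal F(z)\|_s\lesssim_s1+\|z\|_{s+2},\qquad\|d\mathcal F(z)h\|_{s_0}\lesssim\|h\|_{s_0+2},\\
\|\mathcal F(z+h)-\mathcal F(z)-d\mathcal F(z)h\|_{s_0}\lesssim\|h\|_{s_0}^2 .
\end{gathered}
\end{equation}

\subsection{The Nash--Moser iteration}
Let $M_p=M_0^{(3/2)^p}$. Let $\mathcal S_p$ be the projector on the modes $e^{\ii l\cdot\vp}E_k$ with $|l|+k\le M_p$. It preserves equivariance. Let $\cG_0$ be the set of $\xi\in[1,2]^d$ for which \eqref{dio} holds. We construct decreasing compact sets $\cG_p$, and functions $z^p$ defined on $\cG_p$, such that
\begin{equation}\label{ind}
\|\mathcal F(z^p)\|_{s_0}\le M_p^{-30\sigma},\qquad\|z^{j+1}-z^j\|_{\sigma+2}\le M_j^{-20\sigma}\quad(j<p).
\end{equation}
Given $z^p$, let $\cG_{p+1}$ be the set $\cP_\infty$ associated with $\cP=\cG_p$ and $z=z^p$. Let $h^p$ satisfy \eqref{newton} with $g=-\mathcal F(z^p)$, and put $z^{p+1}=z^p+\mathcal S_ph^p$.

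Put $b_p(s)=1+\|z^p\|_s$. For $s\ge s_0+\sigma+2$, the estimates \eqref{newton} and \eqref{moser} give
\[
b_{j+1}(s)\le b_j(s)+C_sM_j^{\sigma+2}\|h^j\|_{s-\sigma-2}\le C'_sM_j^{2\sigma+2}b_j(s).
\]
We have $\prod_{j<p}M_j\le M_p^2$ and $(C_s')^p\lesssim_sM_p$. Hence $b_p(s)\lesssim_sM_p^{5\sigma}$ for every $s$, and the same bound holds for $\|\mathcal F(z^p)\|_s$. The exponent does not depend on $s$. So interpolation between \eqref{ind} and a much higher norm, followed by \eqref{newton}, gives
\begin{equation}\label{hp}
\|\mathcal F(z^p)\|_s\lesssim_sM_p^{-29\sigma},\qquad\|h^p\|_s\lesssim_sM_p^{-23\sigma}\qquad\text{for every }s .
\end{equation}
It follows that
\[
\|\mathcal F(z^{p+1})\|_{s_0}\lesssim M_0^\sigma\|\mathcal F(z^p)\|_\sigma^2+\|h^p\|_{s_0}^2+\|(1-\mathcal S_p)h^p\|_{s_0+2}\lesssim M_p^{-46\sigma}.
\]
Since $M_{p+1}^{-30\sigma}=M_p^{-45\sigma}$, this proves \eqref{ind} at rank $p+1$ for small $\e$.

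By \eqref{hp}, on $\cG_\infty=\bigcap\cG_p$ the sequence converges in $C^\infty$ to a solution $z^\infty$ of $\mathcal F=0$. It satisfies $\|z^\infty-z^0\|_s\lesssim_sM_0^{-23\sigma}$.

\subsection{Measure estimates}
To compare the steps, we regard $p$ as one more parameter. Let
\[
\cP=\{(\xi,p):0\le p\le\infty,\ \xi\in\cG_p\},
\]
with the distance $|\xi-\xi'|+|2^{-p}-2^{-p'}|$. By \eqref{ind}, the family $z(\xi,p)=z^p(\xi)$ satisfies $\|z-z^0\|_\sigma\le M_0^{-\sigma}$ on $\cP$. So Theorem \ref{thm:kam} applies to it. Its construction is pointwise, hence $\xi\in\cG_{p+1}$ if and only if $(\xi,p)\in\cP_\infty$. Since $\cP_\infty$ is closed,
\begin{equation}\label{limit}
(\xi,\infty)\in\cP_\infty\qquad\text{for all }\xi\in\cG_\infty .
\end{equation}

Label the eigenvalues of each block in increasing order. By \eqref{Znu} and Weyl's inequality, the eigenvalues of $Z_\nu$ have Lipschitz constant $O(\eta)$ on $\cP_\nu$. They lie within $O(\eta)$ of those of $\Omega_0$, and they change by $O(2^{-\nu}\eta)$ from $\nu$ to $\nu+1$.

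Fix $l\ne0$, the blocks $k,k'$, the labels and the sign in \eqref{mel}. The choice $\mu=\mu'=0$ covers \eqref{dio}. Let $\mathsf d_\nu(\xi,p)$ be the divisor, and let $\delta$ be the right side of \eqref{mel}. Suppose that $\xi$ is removed at the steps $(p,\nu)$ because $|\mathsf d_\nu(\xi,p)|<\delta$. Put
\[
m=\lceil\log_2(8/\delta)\rceil,\qquad p'=\min(p,m),\qquad\nu'=\min(\nu,m).
\]
Both $(\xi,p)$ and $(\xi,p')$ lie in $\cP_{\nu'}$, and the bounds above give $|\mathsf d_{\nu'}(\xi,p')|<2\delta$. So the parameters removed by this divisor lie in at most $(m+1)^2\le C\delta^{-1/2}$ sets of the form
\begin{equation}\label{bad}
\{\xi:(\xi,p')\in\cP_{\nu'},\ |\mathsf d_{\nu'}(\xi,p')|<2\delta\}.
\end{equation}

\emph{The forced equation.} For small $\e$, the difference quotients of the divisor in the direction of $l$ are at least $1/2$. By Fubini's theorem the set \eqref{bad} has measure at most $C\delta$, with $C$ independent of $\gamma$. There are $O(\jb k^n\jb{k'}^n)$ labels. Summing over $l,k,k'$, we get
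\[
{\rm meas}([1,2]^d\setminus\cG_\infty)\le C\gamma^{1/2}\qquad\text{for }\e<\e_0(\gamma).
\]
We let $\gamma$ tend to zero slowly with $\e$, and take $\cG_\e=\cG_\infty$.

\emph{The sphere.} The divisor differs by $O(\e^2|l|)$ from $\bar\om\cdot l+\mu\pm\mu'$, where $\mu$ and $\mu'$ belong to $\{\mu_k:k\ne k_1,\dots,k_d\}$. As $l\ne0$, this combination is not formally zero. By Lemma \ref{lem:nr}, no parameter is removed when $|l|\le\e^{-1/\tau_0}$.

For larger $l$, the difference quotients in the direction of $\mathsf T^{\top}l$ are at least $c'\e^2|l|-C\e^2\ge\e^2$, by \eqref{z0} and Lemma \ref{lem:twist}. So \eqref{bad} has measure $\lesssim\e^{-2}\delta$, and
\[
{\rm meas}([1,2]^d\setminus\cG_\infty)\lesssim\e^{-2}\sum_{|l|>\e^{-1/\tau_0}}\jb l^{-\tau/2}\Big(\sum_k\jb k^{n-\tau/2}\Big)^2\lesssim\e .
\]
Again we take $\cG_\e=\cG_\infty$.

\subsection{The solutions and their stability}
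Theorem \ref{thm:zoll} now follows, with $Q=z^\infty$, from \eqref{limit} and Theorem \ref{thm:kam}$(iii)$.

For Theorem \ref{thm:main}, fix $\xi\in\cG_\e$ and let $z=z^\infty$, $v=\mathfrak Bz$. The right side of the equation for $\theta$ in \eqref{reduced} is a smooth function of $\vp$, equal to $\rho+O(\e^2)$. By \eqref{dio} we can write it as $\om_0+\od\chi$, with $\chi=O(\e^2)$. Put
\[
Q=\sqrt{\mathfrak m}\,e^{-\ii\chi}(v_0+v).
\]
This gives \eqref{profile} and the stated solutions. The map $\e^{-1}z$ is $C^1$-close to the embedding $z^{(1)}$ of $\T^d$, so $\mathcal T$ is embedded.

To prove \eqref{stab}, we let the mass $\mathfrak a$ of the rescaled solution vary near $1$, with $v_0=(\mathfrak a-\|v\|_{L^2}^2)^{1/2}$. Then $(\theta,\mathfrak a,z)$ are coordinates near $\mathcal T$. Along $\mathcal T$ their differential and its inverse are bounded in every $H^s$, $s\ge0$. The tangent space to $\mathcal T$ is spanned by $\pa_\theta$ and the $X_j$. In the linearized equation $\delta\mathfrak a$ is constant, and $h=\delta z$ solves
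\[
\pa_th+\ii\big(\Omega+\nabla^2N(z)\big)h=\delta\mathfrak a\,g,\qquad g=-\ii\nabla_z\pa_{\mathfrak a}\big[H(v_0+v)\big].
\]
The coefficients are evaluated at $\vp+\om t$. By density we may assume that $h(0)$ is smooth.

The function $g$ is equivariant, and $\mathsf b(g)$ is a gradient in $\vp$. Since $\mathcal F(z)=0$, Proposition \ref{prop:newton} gives an exact smooth quasi-periodic solution of the inhomogeneous equation. After subtracting it, we may assume that $\delta\mathfrak a=0$.

Now $\mathcal E_j=0$, and $\Gamma$ is real by \eqref{iso}. By \eqref{wronski}, $\beta_0=\mathsf b(h(t))$ is constant. Let $h_1$ be given by \eqref{h1}, with this $\beta_0$ and with $g=0$. It is a smooth function on $\T^d\times\Sp^n$, linear in $\beta_0$, and $U^*\cL h_1=0$. By \eqref{dec},
\[
h(t)=X\alpha(t)+h_1+Uw(t),\qquad\alpha(t)\in\R^d .
\]
Apply $U^*$ to the equation. Since $\cL X_j=0$ and $U^*X=0$, the function $\Theta^{-1}w$ solves the equation in Theorem \ref{thm:kam}$(iii)$, with $A$ as in Lemma \ref{lem:normal}. By \eqref{limit}, $\|w(t)\|_{H^s}\le C_s\|w(0)\|_{H^s}$ for all $t$. As $X\alpha(t)$ is tangent to the torus, \eqref{stab} follows.\qed

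\appendix
\section{Proof of Lemma \ref{lem:nr}}

We may restrict $\rho$ to a compact subinterval of $(-n/2,\infty)$, on which $\mu_k=\lambda_k+O(1)$. If the terms $\pm\mu_k\pm\mu_{k'}$ cancel formally, we replace $k$ and $k'$ by $0$. After this, the expression has modulus at least $1$ unless $k,k'\lesssim\jb l$. So for each $l$ there are $O(\jb l^2)$ expressions to consider.

Write a formally nonzero expression as
\[
\phi(\rho)=\sum_{i=1}^mc_i\mu_{j_i},\qquad m\le d+2,\quad c_i\in\Z\setminus\{0\},\quad1\le j_1<\dots<j_m .
\]
No function of this form vanishes identically. Indeed it is analytic for $\rho>-\lambda_{j_1}/2$, and at that endpoint only its first term fails to be smooth. Hence the product
\[
P(\rho)=\prod_{\epsilon\in\{\pm1\}^m}\ \sum_i\epsilon_ic_i\mu_{j_i}
\]
is not identically zero. It is a polynomial in the $\mu_{j_i}^2$ with integer coefficients. So it is a polynomial in $\rho$ with integer coefficients, of degree at most $D_0=2^{d+1}$.

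The leading coefficient of $P$ has modulus at least $1$. If $|P(\rho)|<\delta\le1$, then $\rho$ lies within $\delta^{1/D_0}$ of a root of $P$. So the set where $|P|<\jb l^{-D_0(d+3)}$ has measure at most $2D_0\jb l^{-d-3}$. These measures are summable over all the expressions considered.

By the Borel--Cantelli lemma, for almost every $\rho$ we have $|P(\rho)|\ge\jb l^{-D_0(d+3)}$ with finitely many exceptions. After removing a countable set of $\rho$, none of the $P(\rho)$ vanishes. The function $\phi$ is one factor of $P$. There are fewer than $2D_0$ other factors, and each is $O(\jb l^2)$. The lemma follows with $\tau_0=D_0(d+7)$.\qed

\end{document}
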